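# Topological strings solve deautonomized cluster integrable systems for every Newton polygon

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bershtein, Gavrylenko and Marshakov conjectured that the $q$-difference equations attached to a Newton polygon are solved by the Fourier transform of the topological string partition function. They also proposed that the quantized equations are solved by the refined partition function. We prove the classical and the quantum bilinear equations for every convex lattice polygon. We deduce that these series solve the discrete dimer dynamics, and that the classical solution is the general one.

## 1. Introduction

A convex lattice polygon $\Delta$ defines a toric Calabi–Yau threefold and a cluster integrable system [GK]. The cluster coordinates satisfy $\prod x_f=1$. Replacing this by $\prod x_f=q$ turns the discrete flows into $q$-difference equations, which are $q$-Painlevé equations when $\Delta$ has one interior point. The conjecture of [BGM1, BGM2] (see also [BGT]) says that topological strings solve these equations.

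**Previous results.**

- For $q=1$, Fock [F] solved the dynamics for all polygons by theta functions.
- For $q\ne1$, proofs were known in special cases. These include $q$-Painlevé VI [JNS] and pure $SU(2)$ gauge theory [BS, MN]. Shchechkin [Sh] proved quantum bilinear relations for pure $SU(2)$ theory.
- The $SU(N)$ Toda case was stated as a conjecture in [BGM2]. Semenyakin [Se] proposed a dimer approach and recorded the general case as open.
- Wang, Yang and Zhou proved KP integrability of the unrefined vertex [WYZ1], and of the sum over fermion fluxes for toric diagrams with one loop [WYZ2]. See also [ADKMV, DZ].
- The related but different blowup equations of Huang–Sun–Wang were recently proved for local Hirzebruch surfaces, and conditionally for local $\mathbb P^2$ [Z].

**What is new.** Theorems 1–3 hold for all polygons, with any number of interior points, and include the refined case. No gauge theory description is needed.

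**Method.** Our approach parallels a principle of Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin [ABDKS]: a non-perturbative, theta-summed partition function is a convolution of integrable pieces, and convolution preserves integrability. Here the pieces are topological vertices, and their convolution over all charges is the Fourier series. We need an identity exact in $q$, so we use Kuo's condensation [Ku], which was applied to a single vertex in [JWY]. For the refined case we add a wall-crossing argument, suggested by the framing independence of higher rank Donaldson–Thomas invariants [FMR].

**Scope.** The series are formal, and we make no claim about convergence over $\mathbb C$. We treat spider moves classically and after quantization, and geometric $R$-matrix moves classically. We do not treat other mutations.

## 2. Statement of results

### The partition function

Let $A=\Delta\cap\mathbb Z^2=A^\circ\sqcup\partial$, where $\partial$ is the cyclically ordered set of boundary points. A *leg* is a primitive boundary segment, oriented counterclockwise. Two legs are *parallel* if they lie on the same side of $\Delta$.

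Fix a regular unimodular triangulation. It has $\nu=2\,\mathrm{Area}\,\Delta$ triangles and defines a smooth toric Calabi–Yau threefold $X$. The characters of its torus are $z^u$, where $u$ lies in the lattice $M$ of integral affine functions on $\mathbb Z^2$. For a triangle $\sigma$, restriction to the vertices identifies $M$ with $\mathbb Z^\sigma$. Let $u_{\sigma,1},u_{\sigma,2},u_{\sigma,3}$ be the corresponding basis. The *CY torus* is the subtorus with character lattice $M/\mathbb Z$.

A function $h:A\to\mathbb Z$ gives a line bundle $\mathcal O(h)$. Its sections on the chart $\sigma$ are the $z^u$ with $u+h\ge0$ on $\sigma$. We use the following notation.

- $h_\sigma$ is the affine function that agrees with $h$ on $\sigma$.
- $k_e(h)$ is the increment of $h$ along an oriented edge $e$.
- $\ell_e(h)$ is the degree of $\mathcal O(h)$ on the curve of an interior edge $e$.

By regularity there is $t\in\mathbb R^A$ with all $\ell_e(t)>0$. We call such $t$ *ample*.

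Let $K_\sigma(F)/\prod_i(1-z^{u_{\sigma,i}})$ be the character of an equivariant sheaf $F$ on the chart $\sigma$. With the bar denoting $z\mapsto z^{-1}$, put
$$\chi(F,G)=\sum_\sigma\frac{\overline{K_\sigma(F)}\,K_\sigma(G)}{\prod_i(1-z^{u_{\sigma,i}})}.$$
Unless stated otherwise we restrict to the CY torus, where $\chi(G,F)=-\overline{\chi(F,G)}$.

Fix $\xi\in\mathbb R^2$ of irrational slope, and let $\xi(u)$ be the derivative of $u$ along $\xi$. Let $\mathrm{CT}$ denote the coefficient of $\varepsilon^0$ after substituting $z^u=e^{-\varepsilon\xi(u)}$. For Laurent polynomials put $\operatorname{sgn}\sum c_uz^u=\sum c_u\operatorname{sign}\xi(u)$, with $\operatorname{sign}0=0$.

Writing $w_i=\xi(u_{\sigma,i})$, the classical prepotential is
$$P(h)=-\mathrm{CT}\,\chi(\mathcal O,\mathcal O(h))=-\sum_\sigma\frac{\xi(h_\sigma)^3/6-\xi(h_\sigma)\sum_iw_i^2/24}{w_1w_2w_3}.$$
It is a polynomial on $V=\mathbb R^A/\mathbb R$. Let $P'(h)\in V^*$ be the differential of its cubic part at $h$.

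Let $Y\subset X$ run over proper torus-invariant subschemes of dimension at most one, and let $\beta_Y\in V^*$ be the curve class. Put
$$\operatorname{ind}Y=\tfrac12\operatorname{sgn}\big(\chi(\mathcal O,\mathcal O)-\chi(I_Y,I_Y)\big),\qquad Z(Q,q,y)=\sum_YQ^{\beta_Y}q^{\chi(\mathcal O_Y)}y^{\operatorname{ind}Y}.$$
Up to signs of the variables, $Z$ is the refined partition function defined by the Nekrasov–Okounkov index vertex with slope $\xi$ [NO].

At $y=1$, divide $Z$ by $\prod_{n\geq 1}(1-q^n)^{-n\nu}$. The result is the topological vertex partition function, up to signs of the $Q_e=Q^{\ell_e}$. Its $Q$-coefficients are rational in $q$, with poles only at zero and roots of unity [ORV, MNOP].

### Tau functions

A *configuration* is a sheaf $F=I_Y\otimes\mathcal O(h)$, with $h$ taken modulo constants. Its *boundary* is $h|_\partial\in\mathbb Z^\partial/\mathbb Z$. Put $\operatorname{ind}F=\operatorname{ind}Y$ and
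$$[F]=\big(1,\ h,\ P'(h)+\beta_Y,\ P(h)+\beta_Y(h)+\chi(\mathcal O_Y)\big)\in\Lambda=\mathbb Z\oplus V\oplus V^*\oplus\mathbb R .$$
Define a quantum torus by
$$E(\gamma)E(\gamma')=y^{\langle\gamma,\gamma'\rangle}E(\gamma+\gamma'),\qquad\langle(r,h,\beta,n),(r',h',\beta',n')\rangle=r'n-rn'+\beta'(h)-\beta(h').$$
Choose an ample $t$ and any $t^*\in V^*$. Order the group $\Lambda$ first by $\beta(t)+t^*(h)$, then by $n$, then arbitrarily. Series with well-ordered support and coefficients in $\operatorname{Frac}\mathbb Z[y^{\mathbb R}]$ form a division ring. In it we define
$$\widehat T(\varphi)=\sum_{F\text{ with boundary }\varphi}y^{\operatorname{ind}F}E([F]).$$

At $y=1$ we write $E(r,h,\beta,n)=s^hQ^\beta q^n$ and obtain
$$T(\varphi)=\sum_{h|_\partial=\varphi}s^h\,Q^{P'(h)}q^{P(h)}\,Z(Qq^h,q,1).$$
Put $Q=q^t$ and note that $P(t+h)=P(t)+P'(t)(h)+P'(h)(t)+P(h)$. After rescaling $s$ and dropping a constant, $T$ is therefore the Fourier series $\sum_hs^hq^{P(t+h)}Z(q^{t+h},q,1)$. This is the *dual partition function*, and we always interpret such Fourier series in this way.

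Let four distinct legs cut $\partial$ into consecutive arcs $A_1,\dots,A_4$, with indicator functions $1_{A_i}$.

**Theorem 1.** For every $\varphi$,
$$T(\varphi)\,T(\varphi+1_{A_1}+1_{A_3})=T(\varphi+1_{A_1})\,T(\varphi+1_{A_3})+T(\varphi-1_{A_2})\,T(\varphi-1_{A_4}).$$

The leg charges $k(\varphi)=(k_a(\varphi))_a$ sum to zero and determine $\varphi$. Write $T_{ab}$ for $T$ at the charge $\kappa+\mathbf e_a+\mathbf e_b$, where $\sum\kappa_a=-2$. Theorem 1 is then the Hirota equation $T_{ac}T_{bd}=T_{ab}T_{cd}+T_{ad}T_{bc}$ for legs $a,b,c,d$ in cyclic order.

Call $\psi:\partial\to\mathbb Z$ *unimodal* if each set $\{\psi<n\}$ is an arc, possibly empty or all of $\partial$. Equivalently, $k(\psi)$ has at most two cyclic sign changes. Call $\psi$ *separated* if $\psi+u$ is unimodal for all $u\in M$. Put
$$S(\psi)=\sum_{u\in M:\ \psi+u\ge0\text{ on }\partial}z^u,\qquad\omega(\psi)=\mathrm{CT}\,S(\psi).$$
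This Hilbert series is rational, with denominators $1-z^u$ for nonconstant $u$, so it restricts to the CY torus. If $xx'=y^{2\lambda}x'x$, the *Weyl product* is $x*x'=y^{-\lambda}xx'$. It is commutative and associative on pairwise quasi-commuting elements.

**Theorem 2.** (a) If $\psi$ is separated, then $\widehat T(\varphi)\widehat T(\varphi+\psi)=y^{2\omega(\psi)}\widehat T(\varphi+\psi)\widehat T(\varphi)$.

(b) If the four legs are pairwise non-parallel, then
$$\begin{aligned}\widehat T(\varphi+1_{A_1}+1_{A_3})={}&\widehat T(\varphi)^{-1}*\widehat T(\varphi+1_{A_1})*\widehat T(\varphi+1_{A_3})\\&+\widehat T(\varphi)^{-1}*\widehat T(\varphi-1_{A_2})*\widehat T(\varphi-1_{A_4}).\end{aligned}$$

### Cluster dynamics

Let $\Gamma$ be a minimal bipartite graph on the torus with Newton polygon $\Delta$, with bivalent vertices contracted. It has $\nu$ faces, and its zigzag paths correspond to the legs [GK].

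Fock's discrete Abel map $\mathbf d$ labels the faces and vertices of the universal cover $\widetilde\Gamma$. If an edge $\mathrm{wb}$ lies on zigzags $a,a'$ and separates faces $f,f'$, then
$$\mathbf d(f)=\mathbf d(\mathrm w)+\mathbf e_a,\qquad\mathbf d(f')=\mathbf d(\mathrm w)+\mathbf e_{a'},\qquad\mathbf d(\mathrm b)=\mathbf d(\mathrm w)+\mathbf e_a+\mathbf e_{a'}.\tag{1}$$
Face labels have sum zero, so $\mathbf d(f)=k(\varphi_f)$ for a function $\varphi_f$. Deck translations add the elements of $M/\mathbb Z$ to $\varphi_f$.

The zigzags at a vertex are pairwise non-parallel and occur in the cyclic order of the legs [IU]. We can therefore orient the dual quiver so that each arrow $f\to f'$ carries an arc $I$ with $\varphi_{f'}=\varphi_f+1_I$, and the arcs around each vertex of $\Gamma$ partition $\partial$. Let $B_{fg}=\#(f\to g)-\#(g\to f)$ on the torus, and define $\widetilde B$ likewise on the cover. Define the Weyl product
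$$x_f=\prod^{*}_{g\in\widetilde\Gamma}\widehat T(\varphi_g)^{\widetilde B_{gf}}.\tag{2}$$

**Theorem 3.**

1. The element $x_f$ depends only on the face of $\Gamma$. We have $x_fx_g=y^{2B_{fg}}x_gx_f$, and the Weyl product of all the $x_f$ is $q=E(0,0,0,1)$.
2. A spider move at $f$ transforms (2) by the quantum cluster mutation
$$x_f'=x_f^{-1},\qquad x_g'=\big(x_g*x_f^{\max(B_{fg},0)}\big)\prod_{i=1}^{-B_{fg}}(1+y^{1-2i}x_f),$$
where $\prod_{i=1}^j$ means $(\prod_{i=j+1}^0)^{-1}$ for $j<0$.
3. At $y=1$, exchanging two parallel zigzags across a strip of hexagons transforms (2) by the geometric $R$-matrix of [ILP].
4. At $y=1$, formula (2) is the general solution, in the following sense. Let $q\in\mathbb C^*$ not be a root of unity, and fix $\log q$. Let $s,Q$ take values in the Hahn field $\mathbb K=\mathbb C((\varpi^{\mathbb R}))$, with $|Q_e|<1$. Then the normalized series converge. The values of (2) include every $\mathbb K$-point of $\{\prod x_f=q\}$ whose valuation lies in a certain nonempty open cone. In particular they are Zariski dense.

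These moves generate the generalized cluster modular group [GR]. A sequence of moves returning to $\Gamma$, with its zigzag labels, adds a fixed $\psi$ to every $\varphi_g$. Its $n$-th iterate is thus given by (2) with $\varphi_g+n\psi$.

## 3. Classes of configurations

For an edge $e$ from $m_1$ to $m_2$, put $\eta_e=\det(m_2-m_1,\xi)$. On a counterclockwise triangle, $\eta_e$ is the weight $w_i$ of the opposite vertex. Since $\sum w_i=0$, comparing coefficients gives
$$\xi(h_\sigma)^2/(w_1w_2w_3)=-\sum_{e\subset\sigma}k_e(h)^2/\eta_e .$$
If $\sigma,\sigma'$ lie to the left and right of $e$, then $\xi(t_\sigma)-\xi(t_{\sigma'})=\ell_e(t)\eta_e$. Hence, for every $t\in V$,
$$P'(h)(t)=\frac12\sum_{e\text{ interior}}\ell_e(t)k_e(h)^2+\frac12\sum_{\text{legs }a}\xi(t_{\sigma(a)})\frac{k_a(h)^2}{\eta_a},\tag{3}$$
where $\sigma(a)$ is the triangle containing $a$.

For ample $t$, the first sum is positive definite. For fixed $\beta_Y$, the number $\chi(\mathcal O_Y)$ is bounded below, and each value occurs finitely often [MNOP]. So $\widehat T(\varphi)$ is well defined. For the same reason, the following set is finite:
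$$\Omega_\gamma(\varphi,\varphi')=\{(F,G)\text{ with boundaries }\varphi,\varphi'\text{ and }[F]+[G]=\gamma\}.$$

For $u\in M$ write $F(u)=F\otimes\mathcal O(u)$. Integrating (3) with $t=u$ gives $[F(u)]-[F]=g_u(k)$, where $k$ is the vector of leg charges of $F$ and
$$g_u(k)=\Big(0,\ u,\ \xi(u)\sum_a\frac{k_a+\frac12k_a(u)}{\eta_a}\,k_a(\cdot),\ P(u)+\frac{\xi(u)}2\sum_a\frac{k_a^2+k_ak_a(u)}{\eta_a}\Big).\tag{4}$$

Finally, we have
$$\mathrm{CT}\,\chi(F,G)=\langle[F],[G]\rangle.\tag{5}$$
For line bundles this is the expansion of $-P(h'-h)$. In general, $\chi(F,G)-\chi(\mathcal O(h),\mathcal O(h'))$ is a Laurent polynomial, because $Y$ and $Y'$ are proper. By Serre duality and Riemann–Roch, its value at $z=1$ is $\chi(\mathcal O_Y)-\chi(\mathcal O_{Y'})+(\beta_Y+\beta_{Y'})(h-h')$. This proves (5).

## 4. Convolution and the proof of Theorem 1

The *sites* $\mathbb Z^\sigma/\mathbb Z$ form a triangular lattice, with edges from $v$ to $v+u_{\sigma,i}$. Let $\sigma_L$ be the hexagon of sites with $\max v-\min v\le L$. Encode a site by its representative with $\min v=0$, extended by the value $L$ to the rest of $A$.

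Identifying sites with equal codes glues the hexagons into a triangulated disc $\Delta_L$. Each point of $A$ becomes a site, and each edge $e$ of the triangulation becomes a path $e_L$ of length $2L$. The map $\pi(v)=\min(v-\min v,L)$, taken coordinatewise, retracts the lattice onto $\sigma_L$. It sends adjacent sites to adjacent or equal sites.

For a configuration $F$, let $U_\sigma\subset\mathbb Z^\sigma$ be the set of exponents of its sections on the chart $\sigma$. This is an up-set with finitely many generators $g$. Its height function is
$$H_\sigma(v)=\max\{n:v-n\in U_\sigma\}=\max_g\min_{m\in\sigma}\big(v(m)-g(m)\big).$$
Call $L$ *large* for $F$ if $L>2C$, where the integer $C$ bounds the absolute values of the coordinates of all generators. Then a coordinate with $v(m)\ge\min v+L$ never attains the inner minimum. Omitting it gives the height function on a smaller chart, which does not depend on $\sigma$. Thus there is a single function $H$ on $\Delta_L$ with
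$$H_\sigma(v)=\min v+H(\pi(v)).\tag{6}$$

Call $H:\Delta_L\to\mathbb Z$ *admissible* if it has two properties:

- the functions (6) are nondecreasing;
- on each leg $m_1m_2$ we have $H(v)=\min_i\big(v(m_i)+H(m_i)\big)$.

The function of a configuration is admissible. Conversely, for admissible $H$ the up-sets $\{H_\sigma\ge0\}$ have equal projections to common faces. They glue to a subsheaf of $\mathcal O(H|_A)$ that equals this bundle in codimension one and at the generic points of the noncompact invariant curves. This subsheaf is a configuration.

So $T(\varphi)$ is a convolution. One sums over heights on each hexagon, which gives a vertex with three charged legs, and then over the common values on the paths $e_L$. The glued surface is again a disc, and this is why condensation survives the convolution.

**Lemma 4.** If $F,G$ have height functions $H,H'$, then $H+H'$ determines $[F]+[G]$ and $\chi(F\oplus G,F\oplus G)$.

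*Proof.* On the full torus, the coefficient of $z^v$ in $K_\sigma(F)$ is
$$K(v)=\sum_{J\subset\sigma}(-1)^{|J|}1_{U_\sigma}(v-1_J).\tag{7}$$
Its sum over $v+\mathbb Z$ is $\sum_J(-1)^{|J|}H_\sigma(v-1_J)$. So $H+H'$ determines $K_\sigma(F)+K_\sigma(G)$ on the CY torus. It also determines $h+h'$. The remaining components of $[F]+[G]$ are recovered from (5) by pairing with all line bundles. ∎

Put $\delta=H'-H$. Along a lattice edge, $H_\sigma$ and $H'_\sigma$ each increase by $0$ or $1$, so $\delta$ changes by at most one. Each small triangle therefore has zero or two sides on which $\delta$ changes. Joining their midpoints gives disjoint *level curves*, each separating two fixed consecutive values of $\delta$. Along a leg, $\delta$ is monotone.

Let $c$ be a level curve. Assume that it is closed, or that it ends on two legs where the charges of $F$ and $G$ differ by $\pm1$. Let $D$ be the side of $c$ toward which $\delta$ increases. To *reverse* $c$ is to replace $(H,H')$ by $(H+1_D,H'-1_D)$.

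Reversal exchanges the increments of the two height functions on the edges crossed by $c$, and changes no other increment. Hence:

- The new pair is admissible. On a leg met by $c$, the two restrictions are exchanged up to constants.
- The level curves are the same, and only the co-orientation of $c$ changes.
- Reversal is an involution and preserves $H+H'$.

**Proof of Theorem 1.** Fix $\gamma$, and take $L$ large for all pairs in the three finite sets below.

A pair in $\Omega_\gamma(\varphi,\varphi+1_{A_1}+1_{A_3})$ has two open level curves. By planarity they cut off either $A_1$ and $A_3$ (*type 0*) or $A_2$ and $A_4$ (*type 1*).

For type 0, reverse the curve around $A_1$. By Lemma 4 the result lies in $\Omega_\gamma(\varphi+1_{A_1},\varphi+1_{A_3})$. For any pair in this set, $\delta$ takes the values $-1,0,1,0$ on the four arcs, so its open curves must cut off $A_1$ and $A_3$. The map is therefore a bijection.

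In the same way, reversing the curve around $A_2$ is a bijection from the pairs of type 1 to $\Omega_\gamma(\varphi-1_{A_2},\varphi-1_{A_4})$. ∎

## 5. Proof of Theorem 2

Reversal need not preserve $\operatorname{ind}F+\operatorname{ind}G$. To control the change, we express the Euler form through level curves. Let $\mathrm{Eu}(\delta<0)$ be the Euler characteristic of the full subcomplex of $\Delta_L$ on the sites where $\delta<0$.

**Lemma 5.** If $L$ is large for $F$ and $G$, then in weight zero for the full torus
$$\sum_i(-1)^i\dim\operatorname{Ext}^i(F,G)_0=1-\mathrm{Eu}(\delta<0).$$

*Proof.* Apply the Čech complex of the toric cover on the left, and inclusion–exclusion on the right. It suffices to prove the identity on the chart of each face $\rho$, with $\rho_L$ in place of $\Delta_L$. For the empty face both sides equal $1$.

Let $U,U'\subset\mathbb Z^\rho$ be the up-sets of $F,G$, and define $K$ by (7). A free resolution of $F$ shows that the left side is
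$$\sum_{v\in U'}K(v)=1-\sum_{v\notin U'}K(v).$$
We have $K(v)=0$ unless $H_\rho(v)=0$. Represent each site by its unique $v$ with $H_\rho(v)=0$. Then $v\notin U'$ exactly when $\delta(v)<0$.

The representatives of the vertices of a simplex form a chain $v>v-1_{J_1}>\dots>v-1_{J_j}$. The simplex lies in $\{\delta<0\}$ exactly when its top vertex $v$ does. Let $\Pi_v$ be the poset of nonempty $J$ such that $v-1_J$ lies in $U$ and represents a site of $\rho_L$. The simplices with top vertex $v$ contribute $1-\mathrm{Eu}(\Pi_v)$.

If $\max v-\min v<L$, then $\Pi_v$ is the face poset of the complex $\{J:v-1_J\in U\}$. The contribution is then $K(v)$.

If $\max v-\min v\ge L$, let $J_0$ be the set of maximal coordinates. They exceed $C$, so lowering them by one does not affect membership in $U$. Thus $K(v)=0$. When $\max v-\min v=L$, the poset $\Pi_v$ contains $J_0$ and is stable under $J\mapsto J\cup J_0$. It is therefore contractible, and the contribution is also zero. ∎

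Let $\lambda(F,G)$ be the number of closed level curves across which $\delta$ increases inward, minus the number across which it decreases inward. Let $\psi$ be the boundary of $G$ minus that of $F$.

**Lemma 6.** Suppose $\psi+u$ is unimodal for all but finitely many $u\in M/\mathbb Z$. Then $R(F,G)=\chi(F,G)-S(\psi)$ is a Laurent polynomial. Its constant term is $\lambda(F,G)$ if $\psi$ is unimodal. If $\psi=1_{A_1}+1_{A_3}$, its constant term is $\lambda(F,G)$ minus the type of the pair.

*Proof.* Work first on the full torus. Let $\mathcal C$ be the formal character of $\sum(-1)^i\operatorname{Ext}^i(F,G)$. We claim that $\mathcal C-S(\psi)$ has finite support.

Since $Y,Y'$ are proper, we may assume $F=\mathcal O(h)$ and $G=\mathcal O(h')$. The Čech complex shows that the coefficient of $z^u$ in $\mathcal C$ is $1-\mathrm{Eu}(h'-h+u<0)$, now computed in the original triangulation.

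For all but finitely many $u$ modulo constants, $h'-h+u$ is unimodal on $\partial$, and every interior point has both a higher and a lower neighbour. There are then no closed level curves. The subcomplex is empty if $\psi+u\ge0$ and contractible otherwise, as required. In each remaining class, only finitely many constants contribute. This proves the claim.

Multiplication by $\prod_{\sigma,i}(1-z^{u_{\sigma,i}})$ kills all Čech terms except those of the triangles. Hence the finite series $\mathcal C-S(\psi)$ equals the rational function $\chi(F,G)-S(\psi)$. By Lemma 5, its constant term on the CY torus is
$$\sum_{n\in\mathbb Z}\big(1-\mathrm{Eu}(\delta+n<0)-[\psi+n\ge0]\big),$$
where square brackets denote the indicator of a condition.

Each closed curve contributes $\pm1$, as in the definition of $\lambda$. The remaining contribution at level $n$ vanishes if $\{\psi+n<0\}$ is an arc. If this set consists of two arcs, the contribution is $0$ when they lie in one region and $-1$ otherwise. ∎

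### Wall-crossing

Put $\operatorname{Ind}(F,G)=\operatorname{ind}F+\operatorname{ind}G-\operatorname{sgn}R(F,G)$. Since $\operatorname{sgn}\bar R=-\operatorname{sgn}R$, we have
$$-2\operatorname{Ind}(F,G)=\operatorname{sgn}\Big(\chi(F\oplus G,F\oplus G)-2\chi(\mathcal O,\mathcal O)-S(\psi)+\overline{S(\psi)}\Big).\tag{8}$$
By Lemma 4, reversing closed curves preserves $\operatorname{Ind}$.

Write $R(F,G)=\sum r_uz^u$. For real $\theta$ define
$$W(\theta)=\sum_{(F,G)\in\Omega_\gamma(\varphi,\varphi+\psi)}y^{\operatorname{ind}F+\operatorname{ind}G-\sum_ur_u\operatorname{sign}(\xi(u)-\theta)}.$$
This is a step function with finitely many possible jumps, at points $\theta=\xi(u)$. Since $R(F,G(u))=z^{-u}R(F,G)$, its one-sided values there are
$$W(\xi(u)\pm0)=\sum y^{\operatorname{Ind}(F,G(u))\pm r_u}.$$

Suppose $\psi+u$ is unimodal. Then $r_u=\lambda(F,G(u))$. Take $L$ large for all the pairs $(F,G(u))$, reverse all their closed curves, and twist back by $-u$. By Lemma 4 and (4), this is an involution of $\Omega_\gamma(\varphi,\varphi+\psi)$. It preserves $\operatorname{Ind}(F,G(u))$ and negates $r_u$. **So $W$ does not jump at $\xi(u)$.**

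By (5), $\langle[F],[G]\rangle=\omega(\psi)+\sum_ur_u$. Hence the coefficient of $E(\gamma)$ is
$$y^{\omega(\psi)}W(+\infty)\ \text{ in }\ \widehat T(\varphi)\widehat T(\varphi+\psi),\qquad y^{-\omega(\psi)}W(-\infty)\ \text{ in }\ \widehat T(\varphi+\psi)\widehat T(\varphi).$$

**Proof of (a).** If $\psi$ is separated, then $W$ has no jumps, which proves (a). ∎

In particular, $\omega(0)=0$ and $\omega(-\psi)=-\omega(\psi)$ for separated $\psi$. Evaluating $W$ just above zero also gives
$$\widehat T(\varphi)*\widehat T(\varphi+\psi)=\sum y^{\operatorname{Ind}+\lambda}E([F]+[G]).\tag{9}$$

**Proof of (b).** Suppose $k(\psi)$ has entries $0,\pm1$, with at most one nonzero entry on each side of $\Delta$. Then $\psi+u$ is unimodal for every nonconstant $u$. Indeed, by convexity $k(u)$ consists of a positive block and a negative block, separated by at most two blocks of zeros, each of which is a side.

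It follows that $1_{A_i}$, $1_{A_3}-1_{A_1}$ and $1_{A_2}-1_{A_4}$ are separated. For $\psi=1_{A_1}+1_{A_3}$, the only possible jump of $W$ is at zero. Therefore
$$y^{-\omega(\psi)}\widehat T(\varphi)\widehat T(\varphi+\psi)=\sum y^{\operatorname{Ind}+\lambda-\mathrm{type}}E([F]+[G]).\tag{10}$$
The bijections of Section 4 preserve $\lambda$. We use two facts to show that they preserve $\operatorname{Ind}$.

First, $\overline{S(\psi)}+S(-\psi)$ is constant whenever $\psi+u$ is unimodal for all nonconstant $u$. Indeed, it equals $-\overline{R(F,G)}-R(G,F)$. By Lemma 6, its coefficient at $u\ne0$ is $-\lambda(F,G(-u))-\lambda(G(-u),F)=0$.

Second, put $S_{i,j}=S(i1_{A_1}+j1_{A_3})$ for $i,j\in\{0,\pm1\}$. Let $u$ be nonconstant. Since $u-1_{A_1}-1_{A_3}$ is unimodal,
$$\min_{A_2\cup A_4}u<\max\big(\min_{A_1}u,\ \min_{A_3}u\big).$$
So the condition $u+i1_{A_1}+j1_{A_3}\ge0$ is independent of one of the indices $i,j$. Only constant $u$ therefore contribute to $S_{i,j}+S_{i',j'}-S_{i,j'}-S_{i',j}$. Thus $S_{1,1}+S_{-1,-1}-S_{1,-1}-S_{-1,1}$ is constant, and
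$$S_{1,1}+S_{0,0}=S_{1,0}+S_{0,1},\qquad S_{-1,-1}+S_{0,0}=S_{-1,0}+S_{0,-1}+1.\tag{11}$$
The same holds with $A_2,A_4$ in place of $A_1,A_3$. Note that $\psi=-1_{A_2}-1_{A_4}$ modulo constants.

By these two facts, $S-\bar S$ changes only by a constant under either bijection. So (8) and Lemma 4 show that $\operatorname{Ind}$ is preserved. From (9) and (10) we get
$$\begin{aligned}\widehat T(\varphi)\widehat T(\varphi+\psi)={}&y^{\omega(\psi)}\,\widehat T(\varphi+1_{A_1})*\widehat T(\varphi+1_{A_3})\\&+y^{\omega(\psi)-1}\,\widehat T(\varphi-1_{A_2})*\widehat T(\varphi-1_{A_4}).\end{aligned}$$
By (11), $\omega(\psi)=\omega(1_{A_1})+\omega(1_{A_3})$ and $\omega(\psi)-1=\omega(-1_{A_2})+\omega(-1_{A_4})$. Multiplying on the left by $\widehat T(\varphi)^{-1}$ gives (b). ∎

## 6. Proof of Theorem 3

### Face labels

For distinct faces $f,g$ of $\widetilde\Gamma$, the function $\varphi_f-\varphi_g$ is nonconstant and unimodal. To see this, note that a large disc in $\widetilde\Gamma$ is a reduced plabic graph. Its face labels are distinct and weakly separated [OPS]. So some lifted zigzag separates $f$ from $g$, and no four such zigzags, in cyclic order at infinity, are crossed in alternating directions. Parallel lifts are disjoint, so those that separate $f$ from $g$ are crossed in the same direction. Hence $\mathbf d(f)-\mathbf d(g)$ is nonzero and has at most two sign changes.

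Applying this to all translates of $f$ shows that $\varphi_f-\varphi_g$ is separated. So the elements $\widehat T_f=\widehat T(\varphi_f)$ quasi-commute, and (2) makes sense.

Let $f$ have $2r_f$ sides. Its arrows are alternately outgoing and incoming, and by (1) their arcs follow one another around $\partial$ without gaps. So they cover each point of $\partial$ the same number of times, say $n_f$. The two arcs at a white corner are disjoint and do not cover $\partial$, so $n_f\le r_f-1$. On the torus, $\sum n_f$ is the number of vertices of $\Gamma$, which equals $\sum(r_f-1)$ by Euler's formula. Hence $n_f=r_f-1$.

**Lemma 7.** We have $x_f\widehat T_g=y^{2\delta_{fg}}\widehat T_gx_f$, where $\delta_{fg}$ is $1$ if $f,g$ are translates and $0$ otherwise.

*Proof.* Let $\psi=\varphi_f-\varphi_g+u$, and let $J$ be the set where $\psi$ is minimal. Summing over the arcs $I$ of the arrows at $f$, put
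$$C(u)=\sum_{\rm out}\min(\psi+1_I)-\sum_{\rm in}\min(\psi-1_I)=\sum_{\rm out}[J\subset I]+\sum_{\rm in}[J\cap I\ne\emptyset].$$
If $\psi$ is constant, then $C(u)=r_f$.

Otherwise $J$ is a proper arc. Let $j$ be its first point. Suppose an outgoing arc $I$ ends at the leg $a$, and let $I'$ be the next incoming arc, which starts at $a$. The functions $\psi+1_I$ and $\psi-1_{I'}$ are unimodal, so their minimum sets are arcs. This forces
$$[J\subset I]=[j\in I]-[a\text{ lies inside }J],\qquad[J\cap I'\ne\emptyset]=[j\in I']+[a\text{ lies inside }J].$$
Adding these gives $C(u)=n_f=r_f-1$.

Now consider the series $\sum_{f'}\widetilde B_{ff'}S(\varphi_{f'}-\varphi_g)$. Its coefficients over the class $u+\mathbb Z$ sum to $C(u)$. Its denominators annihilate the series $\sum_{u\in M/\mathbb Z}z^u$. So, as a rational function on the CY torus, it is a single monomial if $\delta_{fg}=1$ and zero otherwise. Take $\mathrm{CT}$ and apply Theorem 2(a). ∎

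### Part 1

Call a function of $k$ *additive* if it is a sum of functions of single coordinates $k_a$. By (1), an additive function $\Phi$ satisfies
$$\Phi(\mathbf d(f))+\Phi(\mathbf d(f'))=\Phi(\mathbf d(\mathrm w))+\Phi(\mathbf d(\mathrm b))\tag{12}$$
on each edge. The alternating sum around a face gives $\sum_g\widetilde B_{gf}\Phi(\mathbf d(g))=0$.

Let $\gamma=(0,u,\beta,n)$, where $u$ is affine and $\beta$ is a combination of the functionals $k_a$. By (3), $\langle\gamma,[F]\rangle$ is an additive function of the charges of $F$. So $E(\gamma)$ quasi-commutes with every $\widehat T_g$ and commutes with every $x_f$. We compute in the abelian group that these $E(\gamma)$ and the $\widehat T_g$ generate under $*$.

By (4), $\widehat T(\varphi+u)=E(g_u(k(\varphi)))*\widehat T(\varphi)$, and $g_u$ is additive. Hence $x_f$ is invariant under translations. The commutation relations follow from Lemma 7.

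Give each edge the weight $\widehat T_f*\widehat T_{f'}$, where $f,f'$ are its two faces. Then $x_f$ is the alternating product of the weights around $f$. Let $u,v$ be a basis of $M/\mathbb Z$. Choose paths from a white vertex $\mathrm w$ to its translates by $u$ and $v$. These paths and their translates bound a fundamental 2-chain of the torus. By (12), the product of all the $x_f$ is therefore $E(\pm\kappa(\mathbf d(\mathrm w)))$, where
$$\kappa(k)=g_u(k+k(v))-g_u(k)-g_v(k+k(u))+g_v(k).$$

The function $\kappa$ is affine in $k$. It vanishes when $\sum k_a=0$, because the twists by $u$ and $v$ commute. Its linear part has only a last component, namely
$$\sum_ak_a\,\frac{\xi(u)k_a(v)-\xi(v)k_a(u)}{\eta_a}=\pm\sum_ak_a.$$
The label $\mathbf d(\mathrm w)$ has sum $-1$, so the product is $q^{\pm1}$. Since $q\widehat T_g=y^2\widehat T_gq$, Lemma 7 shows that it is $q$.

### Part 2

At a square face $n_f=1$. So the outgoing arcs $A_1,A_3$ and the incoming arcs $A_2,A_4$ partition $\partial$. Any three of the four zigzags meet at a vertex, so they are pairwise non-parallel. In particular no $1_{A_i}$ is affine, so $f$ is not adjacent to a translate of itself.

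The move replaces $\varphi_f$ by $\varphi_f+1_{A_1}+1_{A_3}$ at every lift of $f$. By Theorem 2(b) and Lemma 7,
$$\widehat T_f'=\mu\,(1+y^{-1}x_f),\qquad\mu=\widehat T_f^{-1}*\widehat T(\varphi_f+1_{A_1})*\widehat T(\varphi_f+1_{A_3}).$$
For a Weyl monomial $m$ with $mx_f=y^{2j}x_fm$, put $\mathrm{Ad}(m)=m\prod_{i=1}^j(1+y^{1-2i}x_f)$. This map is multiplicative. It sends $\mu$ to $\widehat T_f'$ and fixes the $\widehat T_g$ for all other faces of $\Gamma$.

By the rule for quiver mutation, using $\mu$ in place of $\widehat T'_f$ in (2) for the new graph gives $x_f^{-1}$ and $x_g*x_f^{\max(B_{fg},0)}$. Applying $\mathrm{Ad}$ proves part 2.

### Part 3

Let $f_i\to f_{i+1}$ be the hexagons of a strip of period $n$ between parallel zigzags $a,b$. Let $f_i^\pm$ be the faces at the two ends of the edge between $f_i$ and $f_{i+1}$. Put $x_i=x_{f_i}$ and
$$\Phi_i=1+x_{i+1}+x_{i+1}x_{i+2}+\dots+x_{i+1}\cdots x_{i+n-1}.$$
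The $R$-matrix [ILP] sends $x_i$ to $\Phi_{i-1}/(x_{i+1}\Phi_{i+1})$. It multiplies $x_{f_i^\pm}$ by $x_{i+1}\Phi_{i+1}/\Phi_i$.

Let $c,c'$ be the zigzags through this edge. By (1), the tau functions of $f_i,f_{i+1},f_i^+,f_i^-$ are $T_{bc},T_{bc'},T_{ab},T_{cc'}$, after naming $a,b$ suitably. Exchanging $a$ and $b$ multiplies the first two by $\rho_i=T_{ac}/T_{bc}$ and $\rho_{i+1}=T_{ac'}/T_{bc'}$.

Put $m_i=T_{ab}T_{cc'}/(T_{bc}T_{bc'})$, so that $x_i=m_i/m_{i-1}$. The legs $a,b$ lie on a side that contains neither $c$ nor $c'$. The cyclic order of $a,c,c'$ is the same for all $i$. So Theorem 1 gives $\rho_i-\rho_{i+1}=\pm m_i$, with a sign independent of $i$.

The ratios $r_i=\pm\rho_i/m_i$ are periodic by (4), and they satisfy $r_i=1+x_{i+1}r_{i+1}$. Thus $(1-x_1\cdots x_n)r_i=\Phi_i$, and so $\rho_{i+1}/\rho_i=x_{i+1}\Phi_{i+1}/\Phi_i$. In (2), the variable $x_{f_i^\pm}$ is multiplied by $\rho_{i+1}/\rho_i$, and $x_i$ by $\rho_{i-1}/\rho_{i+1}$. This is the $R$-matrix.

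### Part 4

Let $\Lambda_0=\mathbb Z^{A^\circ}\oplus\frac12\sum_e\mathbb Z\ell_e$. Its rank is $|A^\circ|+|A|-3=\nu-1$, by Pick's formula. By (3), each normalized $T(\varphi)$ is a monomial times a series on the torus $\mathbb T=\operatorname{Hom}(\Lambda_0,\mathbb K^*)$. This series converges when all $|Q_e|<1$. The boundary terms of the monomials are additive and cancel in (2). So the $x_f$ are functions of $p\in\mathbb T$.

Choose $(t,t^*)$ generic. Then $P'(h)(t)+t^*(h)$ has a unique minimizer $h_g$ with boundary $\varphi_g$. By (4), this involves only the $\nu$ faces of $\Gamma$, so the minimizers are constant on an open cone.

The leading term of $\widehat T_g$ is $E([\mathcal O(h_g)])$. Let $E(\gamma_f)$ be the leading term of $x_f$. Taking leading terms in Lemma 7 and in part 1 gives
$$\langle\gamma_f,[\mathcal O(h_g)]\rangle=\delta_{fg},\qquad\sum_f\gamma_f=(0,0,0,1).$$
So the $\gamma_f$ are linearly independent. The only relation among their images in $\Lambda_0$ is that they sum to zero. The leading monomials therefore define a translate of an isogeny, $m:\mathbb T\to\{\prod x_f=q\}$.

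Let $p_0$ have valuation in the cone, and let $\mathfrak m$ be the maximal ideal of the valuation ring. On $p_0(1+\mathfrak m)^{\nu-1}$ we have $x(p)=m(p)(1+\epsilon(p))$, where $\epsilon$ has norm and Lipschitz constant less than one. In residue characteristic zero, an isogeny induces a bijective isometry on principal units. So $x(p)=m(p_0)$ is the fixed point equation of a contraction, and it has a solution. The points $m(p_0)$ are all the points with valuation in an open cone. ∎

## 7. The $SU(N)$ Toda equations

Let $0\le k\le N$. The polygon $Y^{N,k}$ has boundary points $(0,0)$, $(0,-1)$, $(N,0)$, $(N-k,1)$. Triangulate it by joining the top and bottom points to every $(i,0)$.

Write $t_i=t(i,0)$, and let $t_\pm$ be the values at the top and bottom. Put
$$d_i=t_i-t_{i-1},\qquad c=\frac{t_N-t_0}N,\qquad\alpha_i=d_i-c,\qquad\zeta=t_++t_--2t_0-(N-k)c.$$
The Kähler parameters depend only on $\alpha$ and $z=q^\zeta$. Define
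$$\mathcal F=\frac\zeta2\sum\alpha_i^2+\frac k6\sum\alpha_i^3+\frac16\sum_{i<l}(\alpha_l-\alpha_i)^3,$$
$$\tau_j(z)=\sum_{n\in\mathbb Z^N,\ \sum n_i=j}s^n\,(q^{\mathcal F}Z)\big|_{\alpha_i\to\alpha_i+n_i-j/N},$$
where $y=1$ and $\prod s_i=1$. Then $\tau_{j+N}=\tau_j$.

**Corollary 8.**
$$\tau_j(qz)\,\tau_j(q^{-1}z)=\tau_j(z)^2+z^{1/N}\tau_{j+1}(q^{k/N}z)\,\tau_{j-1}(q^{-k/N}z).$$

This is the conjecture of [BGM2, §3.1], with the partition function in its topological string normalization.

*Proof.* Theorem 1 is unaffected if we change $P$ by a linear function or by an additive polynomial in the leg charges. The cubic part of $P$ is $P'(t)(t)/3$. So (3) and summation by parts give, modulo such terms,
$$P(t)\equiv\frac12\sum_id_i^2(t_++t_--t_{i-1}-t_i)-\frac16\sum_i(N-k-2i+1)d_i^3=\mathcal F+\frac N2\zeta c^2-\frac{Nk}3c^3 .$$
Take $A_1,A_3$ to be the bottom and top points. Relative to the first term on the right of Theorem 1, the left side shifts $(\zeta,Nc)$ by $\pm(1,0)$. The last term shifts it by $\pm(k/N,1)$. The corresponding second differences of $\frac N2\zeta c^2-\frac{Nk}3c^3$ are $0$ and $\zeta/N$. ∎

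## References

- [ABDKS] A. Alexandrov, B. Bychkov, P. Dunin-Barkowski, M. Kazarian, S. Shadrin, *Blobbed topological recursion and KP integrability*, arXiv preprint, May 2025.
- [ADKMV] M. Aganagic, R. Dijkgraaf, A. Klemm, M. Mariño, C. Vafa, *Topological strings and integrable hierarchies*, Comm. Math. Phys. 261 (2006).
- [BGM1] M. Bershtein, P. Gavrylenko, A. Marshakov, *Cluster integrable systems, q-Painlevé equations and their quantization*, arXiv:1711.02063.
- [BGM2] M. Bershtein, P. Gavrylenko, A. Marshakov, *Cluster Toda chains and Nekrasov functions*, arXiv:1804.10145.
- [BGT] G. Bonelli, A. Grassi, A. Tanzini, *Quantum curves and q-deformed Painlevé equations*, arXiv:1710.11603.
- [BS] M. Bershtein, A. Shchechkin, *Painlevé equations from Nakajima–Yoshioka blowup relations*, arXiv:1811.04050.
- [DZ] F. Deng, J. Zhou, *Fermionic gluing principle of the topological vertex*, arXiv:1204.5067.
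- [F] V. Fock, *Inverse spectral problem for GK integrable system*, arXiv:1503.00289.
- [FMR] N. Fasola, S. Monavari, A. Ricolfi, *Higher rank K-theoretic Donaldson–Thomas theory of points*, Forum Math. Sigma 9 (2021).
- [GK] A. Goncharov, R. Kenyon, *Dimers and cluster integrable systems*, Ann. Sci. ENS 46 (2013).
- [GR] T. George, S. Ramassamy, *Discrete dynamics in cluster integrable systems from geometric R-matrix transformations*, arXiv:2208.10306.
- [ILP] R. Inoue, T. Lam, P. Pylyavskyy, *On the cluster nature and quantization of geometric R-matrices*, Publ. RIMS 55 (2019).
- [IU] A. Ishii, K. Ueda, *A note on consistency conditions on dimer models*, RIMS Kôkyûroku Bessatsu B24 (2011).
- [JNS] M. Jimbo, H. Nagoya, H. Sakai, *CFT approach to the q-Painlevé VI equation*, J. Integrable Syst. 2 (2017).
- [JWY] H. Jenne, G. Webb, B. Young, *Double-dimer condensation and the PT-DT correspondence*, arXiv:2109.11773.
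- [Ku] E. Kuo, *Applications of graphical condensation for enumerating matchings and tilings*, Theoret. Comput. Sci. 319 (2004).
- [MN] Y. Matsuhira, H. Nagoya, *Combinatorial expressions for the tau functions of q-Painlevé V and III equations*, SIGMA 15 (2019).
- [MNOP] D. Maulik, N. Nekrasov, A. Okounkov, R. Pandharipande, *Gromov–Witten theory and Donaldson–Thomas theory I*, Compos. Math. 142 (2006).
- [NO] N. Nekrasov, A. Okounkov, *Membranes and sheaves*, Algebr. Geom. 3 (2016).
- [OPS] S. Oh, A. Postnikov, D. Speyer, *Weak separation and plabic graphs*, Proc. LMS 110 (2015).
- [ORV] A. Okounkov, N. Reshetikhin, C. Vafa, *Quantum Calabi–Yau and classical crystals*, arXiv:hep-th/0309208.
- [Se] M. Semenyakin, *Topological string amplitudes and Seiberg–Witten prepotentials from the counting of dimers in transverse flux*, arXiv:2206.02162.
- [Sh] A. Shchechkin, *Blowup relations on ℂ²/ℤ₂ from Nakajima–Yoshioka blowup relations*, arXiv:2006.08582.
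- [WYZ1] Z. Wang, C. Yang, J. Zhou, *On a proof of the ADKMV conjecture*, arXiv:2401.12726.
- [WYZ2] Z. Wang, C. Yang, J. Zhou, *Total partition function with fermionic number fluxes of local toric Calabi–Yau threefold and KP integrability*, arXiv:2511.10082.
- [Z] L. Zhao, *Topological string blowup equations via stable pairs*, arXiv:2608.25397.
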